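\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\widetilde{H}}
\newcommand{\Alt}{{\textstyle\bigwedge}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The Hodge conjecture for $K3^{[n]}$-type]{On the Hodge conjecture for
irreducible symplectic varieties of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge conjecture for a very general polarized variety of
$K3^{[n]}$-type in codimension at most $252$, and hence completely if $n\le 252$.
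For larger $n$, the conjecture in codimension $253$ is equivalent to the conjecture
for all powers of the variety. If the endomorphism field of the transcendental
Hodge structure is a CM field, we prove the conjecture for all powers and all $n$.
\end{abstract}

\maketitle

A smooth, projective variety $X$ over $\CC$ is of $K3^{[n]}$-type if it is a
deformation of the Hilbert scheme of $n\ge 2$ points on a K3 surface. Let $q$ be
the Beauville--Bogomolov form, and let $T\subset H^2(X,\QQ)$ be the orthogonal
complement of the N\'eron--Severi group. By Zarhin \cite{Z}, the algebra $E$ of
Hodge endomorphisms of $T$ is a totally real field or a CM field. Put $m=\dim_E T$.

Schlickewei \cite{S} showed that the Hodge classes on $X$ are motivated in the
sense of Andr\'e. Here we ask which of them are algebraic. For $k\ge 1$ put
\begin{equation*}
 p_k(m)=\sum_{j=1}^m \lceil j/k\rceil, \qquad\text{so that}\qquad
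 p_1(m)=\frac{m(m+1)}{2}.
\end{equation*}

\begin{Theorem}
a) If $E$ is a CM field, then the Hodge conjecture holds for all powers of $X$.

b) Assume that $E=\QQ$, or that $E$ is totally real and the Hodge conjecture holds
for $X$ in codimension two. Then the Hodge conjecture holds for $X^k$ in every
codimension $p<p_k(m)$. It holds for $X^k$ in all codimensions if $kn<p_k(m)$.

c) Assume that $E$ is totally real and that $n\ge p_1(m)$. Then the Hodge conjecture
for $X$ in codimension $p_1(m)$ is equivalent to the Hodge conjecture for all
powers of $X$.
\end{Theorem}

A very general polarized $X$ has $E=\QQ$ and $m=22$, and $p_1(22)=253$.

\begin{Corollary}
i) If $n\le 252$ and $X$ has Picard number one, then the Hodge conjecture holds for
$X$, except possibly when $E$ is a real quadratic field.

ii) If $n\le 77$, then the Hodge conjecture holds on each $20$-dimensional moduli
space of polarized varieties of $K3^{[n]}$-type outside a countable union of
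subvarieties of dimension at most $9$.

iii) If $X$ is defined over a finitely generated subfield of $\CC$, then in the
situations of a) and b) the Tate conjecture holds in the same codimensions.
\end{Corollary}

These results fall short of the Hodge conjecture for all varieties of
$K3^{[n]}$-type. We construct no new cycles, and determine instead how far the
known ones reach. Two kinds of classes remain open: the endomorphisms of $T$ if
$E\neq\QQ$ is totally real, and the determinant classes in $\Alt^m_E T$. The latter
are usually met on $X^m$. The proof of c) shows that they occur on $X$ itself as
soon as $n\ge p_1(m)$.

The cycles we use are due to Markman \cite{M3}, \cite{M4} and to Charles and
Markman \cite{CM}. The maps $\eta_i$ below are those of \cite{S}. Their
algebraicity is implicit in \cite{CM} and we do not claim it as new; see also
Floccari and Fu \cite[Thm.\ 4.2]{FF} on the homological motive of $X$. The use of
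invariant theory follows the work of Ram\'on Mar\'{\i} \cite{RM} and Varesco
\cite{V} on powers of K3 surfaces. For K3 surfaces, the analogue of a) follows from
\cite{RM} and Buskin's theorem \cite{B}. A proof of the Hodge conjecture for all
products of K3 surfaces was announced in \cite{O} and then withdrawn. We do not
use it.

\vspace{2ex}
Section \ref{Invariants} contains the facts on algebraic classes and on invariants
that we need. In Section \ref{Markman} we recall Markman's theorems and derive
algebraic generators of the cohomology ring. Section \ref{Proof} proves the Theorem
and the Corollary. Cohomology has rational coefficients. A complex class is called
algebraic if it is a $\CC$-linear combination of cycle classes. For a rational
class this agrees with the usual notion.

\section{Algebraic classes and invariants}\label{Invariants}

\begin{Thm}[Charles--Markman, \cite{CM}]\label{Standard}
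The Lefschetz standard conjecture holds for $X$.
\end{Thm}

By \cite{K}, the conjecture then holds for all powers of $X$, their K\"unneth
projectors are algebraic, and homological and numerical equivalence agree on them.
By Jannsen's theorem \cite{J}, the homological motives cut out from these powers
form a semisimple abelian category. We use two consequences.

\vspace{1ex}
(S1) The K\"unneth components of an algebraic class on $X\times X$ are algebraic.

(S2) Let $f:H^*(X^a)\to H^*(X^b)$ be induced by an algebraic cycle of pure
codimension. Then every algebraic class in the image of $f$ is the image of an
algebraic class.

\vspace{1ex}
\noindent For (S2), note that semisimplicity provides an algebraic correspondence
$g$ with $fgf=f$.

Write $T_\CC=\bigoplus_\tau T_\tau$, where $\tau$ runs through the complex
embeddings of $E$. Each $T_\tau$ has dimension $m$.

\begin{Thm}[Zarhin, \cite{Z}]\label{Zarhin}
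Let $G$ be the Hodge group of $T$.

i) If $E$ is totally real, then the $T_\tau$ are mutually orthogonal and
$G_\CC=\prod_\tau \mathrm{SO}(T_\tau)$.

ii) If $E$ is a CM field, then $q$ identifies $T_{\bar\tau}$ with the dual of
$T_\tau$, and $G_\CC=\prod \mathrm{GL}(T_\tau)$, with one factor for each pair
$\{\tau,\bar\tau\}$.
\end{Thm}

In case i) one has $m\ge 3$, see \cite{vG}. In this case we denote by
$\Alt^m_E T\subset\Alt^m T$ the rational subspace with complexification
$\bigoplus_\tau\Alt^m T_\tau$. It consists of Hodge classes. We regard $\Alt^mT$ as
the space of alternating tensors in $T^{\otimes m}\subset H^{2m}(X^m)$.

Let $(t_a)$ and $(t^a)$ be bases of $T$ which are dual with respect to $q$. For
$e\in E\otimes\CC$ put
\begin{equation*}
 q_e=\sum_a e(t_a)\otimes t^a\in T_\CC\otimes T_\CC .
\end{equation*}
Let $W$ be a finite-dimensional $\QQ$-vector space with a fixed basis. Vectors
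$w_1,\dots,w_j\in W$ define a linear map
\begin{equation*}
 [w_1,\dots,w_j]:T^{\otimes j}\to\Sym(T\otimes W),\qquad
 x_1\otimes\dots\otimes x_j\mapsto\prod_i (x_i\otimes w_i).
\end{equation*}

\begin{Prop}\label{FFT}
The algebra of $G_\CC$-invariants in $\Sym(T_\CC\otimes W)$ is generated by

i) the elements $[w,w'](q_e)$, where $e\in E\otimes\CC$ and $w,w'$ are basis
vectors, and

ii) if $E$ is totally real, the elements $[w_1,\dots,w_m](\omega)$, where
$\omega\in\Alt^mT_\tau$ and $w_1,\dots,w_m$ are distinct basis vectors.
\end{Prop}

\begin{proof}
The algebra is a tensor product indexed by the factors of $G_\CC$, and each factor
of the group acts on one tensor factor. By the first fundamental theorem \cite{W},
the invariants of $\mathrm{SO}(T_\tau)$ are generated by scalar products and
determinants. Those of $\mathrm{GL}(T_\tau)$, acting on vectors and covectors, are
generated by contractions. The scalar products and contractions are the elements in
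i) for which $e$ is a primitive idempotent.
\end{proof}

The following lemma will locate the determinant classes in $H^*(X)$.

\begin{Lem}\label{Multiplicity}
Let $V$ be a non-degenerate quadratic space over $\QQ$, and let $1\le m\le\dim V$.
Let $a_1,a_2,\dots$ be non-negative integers with $\sum_i ia_i\le p_1(m)$. Then the
$\mathrm{O}(V)$-module $\Alt^mV$ occurs in $\bigotimes_i\Sym^{a_i}V$ only if
$a_1=\dots=a_m=1$ and all other $a_i$ vanish. In that case it occurs once.
\end{Lem}

\begin{proof}
Suppose that exactly $s$ of the $a_i$ are non-zero, and that $s<m$. Since $V$ is
self-dual, an occurrence of $\Alt^mV$ gives a non-zero equivariant polynomial map
$f:V^s\to\Alt^mV$. A general $x\in V^s$ spans a non-degenerate subspace $U$ of
dimension $s$, and $f(x)$ is fixed by $\mathrm{O}(U^\perp)$. We have
\begin{equation*}
 \Alt^mV=\bigoplus_{j\ge 1}\Alt^{m-j}U\otimes\Alt^jU^\perp .
\end{equation*}
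For $j\ge1$, the reflections in the vectors of an orthogonal basis of $U^\perp$
have no common non-zero fixed vector in $\Alt^jU^\perp$. Hence $f=0$, a
contradiction.

Thus $s\ge m$, and the inequality forces $a_1=\dots=a_m=1$ and $a_i=0$ for $i>m$. By
\cite{W}, the equivariant endomorphisms of $V^{\otimes m}$ are spanned by the
permutations and by maps whose image is symmetric in some pair of factors.
Antisymmetrization kills the latter and identifies the former up to sign. So the
space of equivariant maps $V^{\otimes m}\to\Alt^mV$ has dimension one.
\end{proof}

\section{Markman's results}\label{Markman}

Let $S$ be a projective K3 surface, let $M=S^{[n]}$, and let $\mathcal I$ be the
ideal sheaf of the universal subscheme in $S\times M$. Equip $\HH=H^*(S)$ with the
Mukai pairing $\langle a,b\rangle=-\int_S a^\vee b$, where $a\mapsto a^\vee$ is
multiplication by $(-1)^i$ in degree $2i$. The Mukai vector of the ideals is
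$v=(1,0,1-n)$, and $\langle v,v\rangle=2n-2$.

For $\lambda\in H^2(M)$ write
\begin{equation*}
 \ch(\mathcal I)\sqrt{\td(S)}\exp(\lambda)=\sum_{i\ge0}u_i,\qquad
 u_i\in\HH\otimes H^{2i}(M).
\end{equation*}
Then $u_0=v\otimes 1$. Since $\langle v,v\rangle\ne0$, there is a unique $\lambda$
with $u_1\in v^\perp\otimes H^2(M)$, and we fix this choice. Define
\begin{equation*}
 \varphi_i:\HH\to H^{2i}(M),\qquad a\mapsto\langle a,u_i\rangle .
\end{equation*}
We have $\varphi_1(v)=0$, and $\varphi_1$ maps $v^\perp$ isometrically onto
$(H^2(M),q)$, see \cite{OG}. For $i\ge1$ put
\begin{equation*}
 \eta_i=\varphi_i\circ(\varphi_1|_{v^\perp})^{-1}:H^2(M)\to H^{2i}(M),\qquad
 \theta_i=\varphi_i(v).
\end{equation*}

\begin{Thm}[Markman, {\cite[Cor.\ 2]{M1}}, {\cite[Thm.\ 3.10, Cor.\ 3.14]{M2}}]
\label{Generators}
i) The classes $\theta_i$ and the images of the $\eta_i$ generate the
$\QQ$-algebra $H^*(M)$.

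ii) The stabilizer $G_v$ of $v$ in the isometry group of $H^*(S,\ZZ)$ acts linearly
on $H^*(M)$ in such a way that all $\varphi_i$ are equivariant. The action is by
ring automorphisms.
\end{Thm}

With the usual notation for the projections from $M\times S\times M$, let
\begin{equation*}
 \mathcal F=R\pi_{13*}\,R\mathcal{H}om(\pi_{12}^*\mathcal I,\pi_{23}^*\mathcal I).
\end{equation*}
This complex has rank $2-2n$. Put
$\kappa=\ch(\mathcal F)\exp\bigl(c_1(\mathcal F)/(2n-2)\bigr)$. Markman deforms the
first cohomology sheaf of $\mathcal F$, as a twisted sheaf, along twistor lines.
The only other cohomology sheaf is a line bundle on the diagonal. This gives

\begin{Thm}[Markman, \cite{M3}, see also \cite{CM}]\label{Kappa}
There is a parallel transport operator $H^*(M)\to H^*(X)$ whose tensor square takes
$\kappa$ to an algebraic class on $X\times X$.
\end{Thm}

We fix such an operator. It respects cup products and $q$, and we use it to regard
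$\kappa$, $\eta_i$ and $\theta_i$ as objects attached to $X$.

\begin{Thm}[Markman, \cite{M4}]\label{Isometries}
Every Hodge isometry of $H^2(X,\QQ)$ is induced by an algebraic cycle on
$X\times X$.
\end{Thm}

Let $h$ be an ample class on $X$. As $T$ is orthogonal to $h$, the Fujiki relation
gives non-zero rational numbers $c,c'$ such that
\begin{align}
 \int_X t\,y\,h^{2n-2}&=c\,q(t,y),\label{Fujiki2}\\
 \int_X r\,s\,t\,y\,h^{2n-4}
  &=c'\bigl(q(r,s)q(t,y)+q(r,t)q(s,y)+q(r,y)q(s,t)\bigr)\label{Fujiki4}
\end{align}
for all $r,s,t\in T$ and $y\in H^2(X)$.

\begin{Prop}\label{Algebraic}
i) The classes $\theta_i$, the classes in $\eta_i(\NS(X))$ and the class
$q_1\in T\otimes T$ are algebraic.

ii) The maps $\eta_i|_T$, the form $q:T\otimes T\to\QQ$ and the projector
$H^*(X)\to T$ are induced by algebraic cycles.
\end{Prop}

\begin{proof}
By Grothendieck--Riemann--Roch, the class $-\sum_{i,j}(-1)^i\langle u_i,u_j\rangle$
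is the product of $\ch(\mathcal F)$ with the exponential of a class of degree two.
Its own component of degree two vanishes, because $\langle u_0,u_1\rangle=0$. So it
equals $\kappa$. Hence the K\"unneth components of $\kappa$ in $H^0\otimes H^{2i}$
and in $H^2\otimes H^{2i}$ are
\begin{equation*}
 -1\otimes\theta_i\qquad\text{and}\qquad
 \kappa_i:=(\mathrm{id}\otimes\eta_i)(q^\vee),
\end{equation*}
where $q^\vee\in H^2\otimes H^2$ is dual to $q$. Both are algebraic by Theorem
\ref{Kappa} and (S1). In particular $q^\vee=\kappa_1$ is algebraic. So is $q_1$,
which differs from $q^\vee$ by a combination of products of divisor classes.

By hard Lefschetz, $\psi(x)=\kappa_{1*}(h^{2n-2}x)$ defines an automorphism of the
Hodge structure $H^2(X)$. It maps $\NS(X)_\QQ$ onto itself, and by (\ref{Fujiki2})
it is multiplication by $c$ on $T$. The map
$\eta_i\circ\psi:x\mapsto\kappa_{i*}(h^{2n-2}x)$ is algebraic. This proves the
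assertions on $\eta_i$. Finally, (\ref{Fujiki2}) shows that $q$ is algebraic on
$T\otimes T$, and that $x\mapsto c^{-1}q_{1*}(h^{2n-2}x)$ is the projector onto $T$.
\end{proof}

\section{Proof of the Theorem}\label{Proof}

Fix $k\ge1$. Let $W$ have the basis $w_{i,l}$ with $1\le i\le 2n$ and $1\le l\le k$.
We grade $R=\Sym(T\otimes W)$ by giving $T\otimes w_{i,l}$ the degree $i$, and we
give this subspace the Hodge structure $T(1-i)$. Consider the ring homomorphism
\begin{equation*}
 \Psi:R\to H^*(X^k),\qquad t\otimes w_{i,l}\mapsto \mathrm{pr}_l^*\,\eta_i(t).
\end{equation*}
By Proposition \ref{Algebraic}, it has the following property.

\vspace{1ex}
$(*)$ For basis vectors $w_1,\dots,w_j$, the map
$\Psi\circ[w_1,\dots,w_j]:T^{\otimes j}\to H^*(X^k)$ is induced by an algebraic
cycle on $X^j\times X^k$.

\vspace{1ex}
Let $A^j\subset H^{2j}(X^k)$ be the space of algebraic classes. By Theorem
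\ref{Generators} i) and Proposition \ref{Algebraic} i), the map
\begin{equation*}
 \bigoplus_{j\le p}A^{p-j}\otimes R_j\to H^{2p}(X^k),\qquad
 a\otimes r\mapsto a\,\Psi(r)
\end{equation*}
is surjective. It is a morphism of polarizable Hodge structures, so it is also
surjective on Hodge classes. The Hodge classes in $R_j$ are the $G$-invariants.
This proves:

\vspace{1ex}
$(**)$ The Hodge conjecture holds for $X^k$ in codimension $p$, provided that $\Psi$
takes those generators of Proposition \ref{FFT} which have degree at most $p$ to
algebraic classes.

\vspace{2ex}
\noindent a) Let $E$ be a CM field. We first recall why the elements $e$ with
$e\bar e=1$ span $E$ over $\QQ$. Their span is a subring of $E$, hence a subfield.
If $\bar x=-x$, this subfield contains $e=(1+x)/(1-x)$ and therefore
$x=(e-1)/(e+1)$. Such elements $x$ generate $E$.

Complex conjugation on $E$ is the adjunction with respect to $q$. So an element with
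$e\bar e=1$ is a Hodge isometry of $T$. Extended by the identity on $\NS(X)_\QQ$, it
is algebraic by Theorem \ref{Isometries}. Hence $q_e=(e\otimes\mathrm{id})(q_1)$ is
algebraic for every $e\in E\otimes\CC$. There are no generators of type ii), and a)
follows from $(*)$ and $(**)$.

\vspace{2ex}
\noindent b) We claim that again all $q_e$ are algebraic. For $E=\QQ$ this is
Proposition \ref{Algebraic}. Otherwise let $e\in E$. The Hodge class
$\alpha=\sum_a e(t_a)\,t^a\in H^4(X)$ is algebraic by assumption. Since $e$ is
self-adjoint, (\ref{Fujiki4}) gives
\begin{equation*}
 q_{1*}\bigl(\alpha\,h^{2n-4}\,t\bigr)=c'\bigl(\Tr(e|T)\,t+2e(t)\bigr),
 \qquad t\in T .
\end{equation*}
Thus $e$ is induced by an algebraic cycle, and the claim follows.

A generator of type ii) involves $m$ distinct basis vectors of $W$. There are at
most $k$ basis vectors of each degree. So the $j$-th smallest of their degrees is at
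least $\lceil j/k\rceil$, and the generator has degree at least $p_k(m)$. Now $(*)$
and $(**)$ give the Hodge conjecture in codimension $p<p_k(m)$. If $kn<p_k(m)$, this
covers all codimensions up to half the dimension of $X^k$. The others follow by hard
Lefschetz.

\vspace{2ex}
\noindent c) Put $N=p_1(m)$, so that $N\le n$. The main point is that the map
\begin{equation*}
 \delta:\Alt^mH^2(X)\to H^{2N}(X),\qquad
 x_1\wedge\dots\wedge x_m\mapsto\det\bigl(\eta_i(x_j)\bigr)_{1\le i,j\le m}
\end{equation*}
is injective. This can be checked on $M$.

By Theorem \ref{Generators} ii), the kernel of $\delta$ is stable under $G_v$. By
Borel's density theorem it is stable under $\mathrm{SO}(v^\perp)$. Since $v^\perp$
has odd dimension $23$, its exterior powers are irreducible under this group. It
therefore suffices to show that $\delta\neq0$.

Let $V=H^2(S)\subset v^\perp$. As $X$ is projective, we have $m\le22=\dim V$.
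Nakajima's operators $\mathfrak q_i$ identify $H^*(M)$ with a sum of tensor products
of symmetric powers of $H^*(S)$, see \cite{N}. This defines an algebraic action of
$\mathrm O(V)$ on $H^*(M)$. The operators $\mathfrak q_i$, the classes $u_i$ and the
cup product are flat in families of K3 surfaces and of their Douady spaces. The
monodromy group of $S$ has finite index in $\mathrm O(H^2(S,\ZZ))$ and contains
reflections \cite[Ch.\ 7]{H}, so it is Zariski dense in $\mathrm O(V)$. Hence the
surjection
\begin{equation*}
 \bigotimes_{i=1}^{2n}\Sym(\HH)\to H^*(M)
\end{equation*}
given by $\varphi_i$ on the $i$-th factor is $\mathrm O(V)$-equivariant.

Since $N\le n$, Nakajima's theorem gives an equivariant injection
\begin{equation*}
 V^{\otimes m}\to H^{2N}(M),\qquad x_1\otimes\dots\otimes x_m\mapsto
 \mathfrak q_1(x_1)\cdots\mathfrak q_m(x_m)\,\mathfrak q_1(1)^{n-N}|0\rangle .
\end{equation*}
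So $\Alt^mV$ occurs in $H^{2N}(M)$. On the other hand, $\HH$ is the sum of $V$ and
two trivial modules. By Lemma \ref{Multiplicity}, the part of the source which maps
to $H^{2N}(M)$ contains exactly one copy of $\Alt^mV$. This copy consists of the
alternating tensors with one entry from $V$ in each of the first $m$ factors. By
complete reducibility its image is non-zero. But this image is
$\delta(\Alt^m\varphi_1(V))$. Thus $\delta$ is injective.

\vspace{1ex}
Assume now the Hodge conjecture for $X$ in codimension $N$. By Proposition
\ref{Algebraic}, the projector $\pi:H^*(X^m)\to\Alt^mT$ and the map $\delta\circ\pi$
are algebraic. For $\omega\in\Alt^m_ET$, the class $\delta(\omega)$ is a Hodge
class, hence algebraic. By (S2) it equals $\delta(\pi(z))$ for an algebraic class
$z$. As $\delta$ is injective, $\omega=\pi(z)$ is algebraic.

It follows that a generator $\omega_\tau$ of $\Alt^mT_\tau$ is algebraic for every
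$\tau$. In $\omega_\tau\otimes\omega_\tau$, contract the last $m-1$ entries of the
first factor against those of the second by means of $q$. This is an algebraic
operation by Proposition \ref{Algebraic}. In an orthonormal basis $(x_a)$ of
$T_\tau$, the result is a non-zero multiple of $\sum_a x_a\otimes x_a$. That is the
class $q_e$ for the idempotent $e$ belonging to $\tau$. So all $q_e$ and all
$\omega_\tau$ are algebraic, and $(*)$ and $(**)$ give the Hodge conjecture for all
powers of $X$. The converse is clear. \qed

\vspace{2ex}
\noindent\emph{Proof of the Corollary.}
i) We have $[E:\QQ]\,m=22$. If $E$ is totally real, then $m\ge3$ leaves only
$E=\QQ$ and $[E:\QQ]=2$. Apply a) and b).

ii) By a) and b), we may assume that $E$ is totally real, and that $E\ne\QQ$ or
$p_1(m)\le77$. In both cases $m\le 11$. There are countably many choices for $T$ and
for the action of $E$. Once these are fixed, the period lies on a quadric of
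dimension $m-2\le9$ in one of the spaces $\mathbb P(T_\tau)$. The claim follows from
the local Torelli theorem and the algebraicity of Hodge loci.

iii) The Mumford--Tate conjecture holds for $X$ and its powers \cite{F}. So the
$\ell$-adic classes fixed by an open subgroup of the Galois group are
$\QQ_\ell$-linear combinations of Hodge classes. \qed

\end{document}
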